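\documentclass[12pt]{amsart}

\usepackage{mathrsfs,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\let \la=\lambda
\let \e=\varepsilon
\let \d=\delta
\let \a=\alpha
\let \b=\beta
\let \si=\sigma
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cA}{{\mathcal A}}

\begin{document}
\title[Bounds for the Carleson operator]
{Weighted and $L^p$ bounds for the Carleson operator via dyadic positive operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We dominate the Carleson operator $\C$ by dyadic positive operators with variable coefficients, and we show that large coefficients are rare. This gives:
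(i) the sharp linear bound $\|\C\|_{L^p(w)}\le c(p)\|w\|_{A_p}$ for $p>(3+\sqrt5)/2$;
(ii) an $A_2$ bound with exponent $3/2$, up to a logarithm, instead of $2$;
(iii) an improvement of Hunt's bound $(p-1)^{-2}$ for the $L^p$ norm of $\C$ to $(p-1)^{-3/2}$, up to a logarithm, and hence the local boundedness of $\C$ from $L(\log L)^{\gamma}$ to $L^1$ for every $\gamma>3/2$.
Any smaller exponent in (ii) would imply almost everywhere convergence of Fourier series in $L(\log L)^{\gamma}$ for some $\gamma<1$. The main new tool is a multiscale form of Chang's lemma on large Fourier coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the Hilbert transform, and let $e_\xi(y)=e^{2\pi i\xi y}$. The Carleson operator is defined by
$$\C f(x)=\sup_{\xi\in\R}|H(fe_{-\xi})(x)|.$$

For a weight $w$ and $1<p<\infty$, set $\si=w^{1-p'}$ and
$$\|w\|_{A_p}=\sup_Qw_Q(\si_Q)^{p-1},\qquad \|w\|_{A_\infty}=\sup_Q\frac1{w(Q)}\int_QM(w\chi_Q).$$
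Here $Q$ runs over all intervals, $f_Q$ is the mean of $f$ over $Q$, and $M$ is the Hardy--Littlewood maximal operator.

A {\it dyadic grid} ${\mathscr D}$ is a family of intervals with lengths $a2^k$, $k\in{\mathbb Z}$, where $a>0$ is fixed, such that the intervals of each length partition $\R$ and any two intervals are nested or disjoint. A family $\cS\subset{\mathscr D}$ is {\it sparse} if one can choose pairwise disjoint subsets of the intervals $Q\in\cS$, each of measure at least $|Q|/2$. The corresponding dyadic positive operator is
$$\cA_{\cS}f=\sum_{Q\in\cS}f_Q\chi_Q.$$

The operator $\C$ is bounded on $L^p$ by the theorems of L. Carleson \cite{C} and R. Hunt \cite{Hu}, and on $L^p(w)$, $w\in A_p$, by the theorem of R.~Hunt and W.-S. Young \cite{HY}. The known quantitative bounds go back to Hunt's inequality
\begin{equation}\label{hunt}
|\{x:\C\chi_F(x)>\la\}|\le c\frac{|F|}{\la}\log\frac1\la\qquad(0<\la<1/2).
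\end{equation}
It yields
\begin{equation}\label{huntp}
\|\C\|_{L^p}\le \frac c{(p-1)^{2}}\qquad(1<p\le2)
\end{equation}
and the local boundedness of $\C$ from $L(\log L)^2$ to $L^1$; see also \cite{Li}. To our knowledge, the exponent $2$ in these two results has not been lowered.

For Calder\'on--Zygmund operators the sharp power of $\|w\|_{A_p}$ is $\max(1,\frac1{p-1})$. This is the $A_2$ theorem of T. Hyt\"onen \cite{H2}, and A.~Lerner \cite{L} derived it from a domination by the operators $\cA_{\cS}$. F. Di Plinio and A. Lerner \cite{DL} applied this method to $\C$, continuing the work of L. Grafakos, J.~Martell and F. Soria \cite{GMS}. They proved that $\|\C\|_{L^p(w)}$ is linear in $\|w\|_{A_q}$ for $q<p$. In terms of $\|w\|_{A_p}$ they obtained, up to an iterated logarithm, the power $\max(p',\frac2{p-1})$. This exceeds the Calder\'on--Zygmund power for every $p$.

The following theorem is our main result.

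\begin{theorem}\label{main}
Let $1<p<\infty$ and $w\in A_p$. Then
$$
\|\C\|_{L^p(w)}\le c(p)\|w\|_{A_p}^{\frac1p}\Big(\|w\|_{A_\infty}^{\frac1{p'}}+\|\si\|_{A_\infty}^{\max(1,\frac12+\frac1p)}\log^3(e+\|\si\|_{A_\infty})\Big).
$$
\end{theorem}

This lowers the power of $\|w\|_{A_p}$ for every $p$. For $p>\frac{3+\sqrt5}2$ we get the linear bound, which is sharp. For $p=2$ we get
\begin{equation}\label{a2}
\|\C\|_{L^2(w)}\le c\|w\|_{A_2}^{3/2}\log^3(e+\|w\|_{A_2}),
\end{equation}
and by extrapolation the exponent $2$ in (\ref{huntp}) drops to $3/2$, up to a logarithm. We do not prove that the exponent in (\ref{a2}) is sharp. We do show that any smaller exponent would replace the logarithm in (\ref{hunt}) by a power of it less than one. These consequences are derived in Section~2.

In the usual sparse bound for $\C$, every interval of $\cS$ carries the worst constant allowed by (\ref{hunt}). Our point is that this constant can be attained only on few intervals. We formulate this for a dyadic model of $\C$, to which Theorem \ref{main} is reduced in Section 3.

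For $J\in{\mathscr D}$, let $\widehat J$ be the parent of $J$, and let $r_J$ equal $1$ on the right half of $J$, $-1$ on the left half, and $0$ elsewhere. A {\it tree} with top $Q_0$ is a finite family $\K$ of dyadic subintervals of $Q_0$ which contains $Q_0$ and, together with each $J\ne Q_0$, contains $\widehat J$ and both children of $\widehat J$. Set
$$\C_{\K}f(x)=\sup_{\xi\in\R}\Big|\sum_{J\in\K,\,J\ne Q_0}\big((fe_{-\xi})_J-(fe_{-\xi})_{\widehat J}\big)r_J(x)\Big|.$$
The packing constant of a family $\cS$ with respect to a weight $u$ is
$$\Lambda(\cS,u)=\sup_{R\in\cS}\frac1{u(R)}\sum_{Q\in\cS,\,Q\subset R}u(Q).$$

\begin{theorem}\label{dom}
Let $\K$ be a tree with top $Q_0$, and let $u,v$ be positive integrable functions on $Q_0$. Assume that for some $d,C_0\ge1$,
\begin{equation}\label{rh}
(u^{1+1/d})_J\le C_0(u_J)^{1+1/d}\qquad(J\in\K),
\end{equation}
and put $L=\log(e+d)$. Then there are a sparse family $\cS\subset\K$ and numbers $0\le\b_Q\le cd$ such that
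\begin{equation}\label{form}
\int_{Q_0}(\C_{\K}u)v\,dx\le 16\sum_{Q\in\cS}\b_Qu_Qv_Q|Q|,
\end{equation}
and for $t\ge c$ the families $\cS_t=\{Q\in\cS:\b_Q>t\}$ satisfy
\begin{equation}\label{packu}
\Lambda(\cS_t,u)\le c\,\frac{d^2L^3}{t^2}
\end{equation}
and
\begin{equation}\label{packv}
\Lambda(\cS_t,v)\le c\,\frac{dL}{t}.
\end{equation}
The constant $c$ depends only on $C_0$.
\end{theorem}

The bound $\b_Q\le cd$ is the dyadic counterpart of (\ref{hunt}). The new information is in (\ref{packu}) and (\ref{packv}). For comparison, $\Lambda(\cS,u)$ can be of order $d$, and $\Lambda(\cS,v)$ can be arbitrarily large. The proofs rest on the following ingredients.

\begin{list}{\labelitemi}{\leftmargin=1em}
\item
The representation of $H$ by dyadic shifts, due to S. Petermichl \cite{P}. It leads to the martingales $\theta_\xi(J)=(ue_{-\xi})_J$. We select the relevant frequencies $\xi$ as in Carleson's paper \cite{C}, and we combine an exponential inequality with a union bound, in the spirit of \cite{GHS}. This gives a short proof of $\b_Q\le cd$. In particular, we do not use the Carleson--Hunt theorem.
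\item
A bound for the jumps of all the martingales $\theta_\xi$ at once (Theorem~\ref{decom}). This is the main new point, and it gives (\ref{packu}). A weight satisfying (\ref{rh}) may have exponentially many (in $d$) Fourier coefficients of relative size $\tau$. However, by the lemma of M.-C. Chang \cite{Ch}, their frequencies are generated by about $d\tau^{-2}$ of them. We run the entropy proof of that lemma \cite{IMR,Le} down the dyadic tree. We then show that $n$ generators affect only about $n\log n$ scales.
\item
A product of exponentials taken along a whole branch of $\cS$. With it, the union bound over the frequencies is paid once per branch rather than once per interval. This gives (\ref{packv}).
\item
The testing theorem of M. Lacey, E. Sawyer and I. Uriarte-Tuero \cite{LSU}. As in \cite{HL}, the two packing constants enter the two testing conditions separately.
\end{list}

Section 2 contains the applications of Theorem \ref{main}. Section 3 deals with the dyadic shift, and Section 4 with the jumps of the martingales $\theta_\xi$. Theorem \ref{dom} is proved in Section 5, and Theorem \ref{main} in Section~6.

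We write $a_+=\max(a,0)$. The letter $c$ stands for a constant which may change from line to line. In Sections 4 and 5 it depends only on~$C_0$, and $\K,u,v,d,L$ are as in Theorem \ref{dom}.

\section{Applications}

\subsection{Bounds in terms of $\|w\|_{A_p}$}
Recall that $\|w\|_{A_\infty}\le c(p)\|w\|_{A_p}$ and $\|\si\|_{A_\infty}\le c(p)\|w\|_{A_p}^{1/(p-1)}$. Let $p_0=\frac{3+\sqrt5}2$, so that $\frac1p+\frac1{p-1}<1$ exactly when $p>p_0$. Theorem \ref{main} implies the following.

\begin{cor}\label{corap}
If $p>p_0$, then
$$\|\C\|_{L^p(w)}\le c(p)\|w\|_{A_p}.$$
If $1<p\le p_0$, then $\|\C\|_{L^p(w)}\le c(p)\|w\|_{A_p}^{\a_p}\log^3(e+\|w\|_{A_p})$, where
$$\a_p=\frac3{2(p-1)}\quad(1<p\le2),\qquad \a_p=\frac1p+\frac1{p-1}\quad(2\le p\le p_0).$$
\end{cor}

The linear bound is best possible, since $\C f\ge|Hf|$ and it is best possible for $H$ \cite{B}.

\subsection{The Carleson--Hunt inequality near $L^1$}
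\begin{cor}\label{corlp}
For $1<p\le2$,
$$\|\C\|_{L^p}\le\frac c{(p-1)^{3/2}}\log^3\frac e{p-1}.$$
Consequently, for every $\gamma>3/2$ the operator $\C$ is bounded from $L(\log L)^\gamma(0,1)$ to $L^1(0,1)$.
\end{cor}

\begin{proof}
We use Rubio de Francia's iteration, as in \cite{LPR}. Given $f\in L^p$, $f\ne0$, let $F=\sum_{k\ge0}(2\|M\|_{L^p})^{-k}M^k|f|$. Then $|f|\le F$, $\|F\|_{L^p}\le2\|f\|_{L^p}$ and $MF\le\frac c{p-1}F$. Hence $w=F^{p-2}$ satisfies $\|w\|_{A_2}\le\frac c{p-1}$. By H\"older's inequality,
$$\|\C f\|_{L^p}\le\|\C f\|_{L^2(w)}\|F\|_{L^p}^{1-p/2},$$
while $\|f\|_{L^2(w)}\le\|f\|_{L^p}^{p/2}$. It remains to apply (\ref{a2}). The second statement follows from the first by Yano's extrapolation theorem \cite{Y}.
\end{proof}

Thus the optimal exponent in (\ref{huntp}) lies between $1$, the exponent for $H$, and $3/2$. We do not know its value.

\subsection{On the sharpness for $2\le p\le p_0$}
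\begin{prop}\label{sharp}
Assume that for some $1<p<\infty$ and $\a\ge1$ we have $\|\C\|_{L^p(w)}\le c\|w\|_{A_p}^{\a}$ for all $w\in A_p$. Let $\gamma=(p-1)(\a-\frac1p)$. Then for every set $F$ of finite measure,
\begin{equation}\label{better}
|\{x:\C\chi_F(x)>\la\}|\le c\frac{|F|}\la\Big(\log\frac1\la\Big)^\gamma\qquad(0<\la<1/2).
\end{equation}
\end{prop}

\begin{proof}
Let $|F|>0$. Put $\d=1/\log(e^2/\la)$, $\mu=\la\d^\gamma$, $m=M\chi_F$, and
$$\si=\chi_F+\d m^{1-\d},\qquad w=\si^{1-p}.$$
By the Coifman--Rochberg inequality \cite{CR}, $(m^{1-\d})_Q\le\frac c\d\inf_Qm^{1-\d}$. Hence $\si_Q\le c\inf_Qm^{1-\d}\le\frac c\d\inf_Q\si$, and so $\|w\|_{A_p}\le c\d^{1-p}$. Also, $w(F)\le|F|$. Almost everywhere on $\{m\le\mu\}$ we have $\si\le\d\mu^{1-\d}\le c\d\mu$. Therefore,
$$|\{\C\chi_F>\la,\ m\le\mu\}|\le c(\d\mu)^{p-1}\la^{-p}\d^{-\a p(p-1)}|F|=c\d^{-\gamma}\frac{|F|}\la.$$
The set $\{m>\mu\}$ obeys the same bound by the weak type of $M$.
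\end{proof}

We have $\gamma<1$ exactly when $\a<\frac1p+\frac1{p-1}$. By the arguments of P.~Sj\"olin \cite{S} and N. Antonov \cite{A}, inequality (\ref{better}) gives almost everywhere convergence of Fourier series in $L(\log L)^{\gamma'}$ for all $\gamma'>\gamma$. So for $2\le p\le p_0$ the exponent $\a_p$ is optimal unless convergence holds in $L(\log L)^{\gamma'}$ for some $\gamma'<1$. As far as we know, this question is open. Divergence is known for $\gamma'<1/2$ \cite{K}.

\section{The dyadic shift}

The next theorem is due to S. Petermichl \cite{P}; we use the form given in \cite{H1}.

\begin{theorem}\label{pet}
Let ${\mathbb S}_{\mathscr D}f=\sum_{J\in{\mathscr D}}(f_J-f_{\widehat J})r_J$. There are a constant $c$ and a probability measure on the set of dyadic grids such that
$$\langle Hf,g\rangle=c\,{\mathbb E}_{\mathscr D}\langle{\mathbb S}_{\mathscr D}f,g\rangle\qquad(f,g\in L^2).$$
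\end{theorem}

It follows that
\begin{equation}\label{red}
\|\C\|_{L^p(w)}\le c\sup_{\K}\|\C_{\K}\|_{L^p(w)},
\end{equation}
where the supremum is over all trees in all grids. Indeed, it suffices to consider $f\in C_c^\infty$ and finitely many frequencies $\xi$. Split $\R$ into sets $E_\xi$ according to where the maximum over $\xi$ is attained. Apply Theorem \ref{pet} to $fe_{-\xi}$ and $g\chi_{E_\xi}$, with $g$ bounded and compactly supported, and sum over $\xi$. The series defining ${\mathbb S}_{\mathscr D}$ converges in $L^2$, and its part with $2^{-k}\le|J|<2^k$ splits into sums over trees with disjoint tops. This gives (\ref{red}).

\begin{definition}
An interval of a tree is a {\it leaf} if its children are not in the tree. A complex function $\theta$ on a tree is a {\it martingale} if its value at each interval other than a leaf is the mean of its values at the children.

A {\it chain} is a sequence $W=(J_0,\dots,J_k)$, $k\ge0$, of intervals of the tree, each a child of the preceding one. The pairs $(J_{i-1},J_i)$ are its {\it steps}. We label a step by its larger interval, and we write $W^\circ=\{J_0,\dots,J_{k-1}\}$. A {\it subchain} consists of consecutive terms of $W$. Set
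$$T_W\theta(x)=\chi_{J_k}(x)\sum_{i=1}^k\big(\theta(J_i)-\theta(J_{i-1})\big)r_{J_i}(x),\qquad T^*\theta=\max_W|T_W\theta|.$$
For $\e>0$, the {\it truncated variation} of $\theta$ on $W$ is
$$V_\e(\theta;W)=\max_{i_0<\dots<i_s}\sum_{j=1}^s\big(|\theta(J_{i_j})-\theta(J_{i_{j-1}})|-\e\big)_+.$$
\end{definition}

Observe that any $s$ steps of $W$ contribute at most $s\e+V_\e(\theta;W)$ to $|T_W\theta|$.

Let $\theta$ be a martingale on a tree with top $Q$, and let $|\theta|\le a$. By orthogonality, $\sum_{J\subset I}|\theta(J)-\theta(\widehat J)|^2|J|\le5a^2|I|$ for every $I\ne Q$, and likewise for $I=Q$ with the term $J=Q$ omitted. Thus the function $\sum_{J\ne Q}(\theta(J)-\theta(\widehat J))r_J$ has dyadic $BMO$ norm at most $\sqrt5a$. Since $T^*\theta$ is at most twice its dyadic maximal function, the John--Nirenberg inequality gives absolute constants $c_0>0$ and $C_1\ge1$ such that
\begin{equation}\label{jn}
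\int_Q\exp(c_0T^*\theta/a)\,dx\le C_1|Q|.
\end{equation}
We need a version of (\ref{jn}) which is sensitive to the oscillation of $\theta$ on each chain.

\begin{lemma}\label{expl}
Let $\theta$ be a martingale on a tree with top $Q$, with $|\theta|\le1$, and let $\e>0$. There is a function $Z\ge0$ with $\int_QZ\le(1+\e^{-2})|Q|$ such that for all chains $W$ and all $x$,
$$|T_W\theta(x)|\le c_1\e\log(e+Z(x))+c_1V_\e(\theta;W),$$
where $c_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Define a family ${\mathcal F}$ as follows: $Q\in{\mathcal F}$, and the successors of $F\in{\mathcal F}$ are the maximal intervals $J\subset F$ of the tree with $|\theta(J)-\theta(F)|>2\e$. The increments of $\theta$ between generations of ${\mathcal F}$ are orthogonal, so $\sum_{F\in{\mathcal F}}|F|\le(1+\e^{-2})|Q|$.

The block of $F$ consists of the intervals $J\subset F$ of the tree which are not contained in a successor of $F$. Let $Y_F=\max|T_W\theta|$ over the chains lying in this block. Then $Y_F$ is constant on each successor of $F$. Adding to the block the missing siblings of its members $J\ne F$, we get a tree on which $|\theta-\theta(F)|\le6\e$. Hence, by (\ref{jn}), the function $X_F=(2C_1)^{-1}\exp(c_0Y_F/6\e)$ satisfies $\int_FX_F\le|F|/2$. Put
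$$Z=\sum X_{F_0}X_{F_1}\cdots X_{F_s}\chi_{F_s},$$
where the sum is over all $s\ge0$ and all sequences in ${\mathcal F}$ in which each $F_j$, $j\ge1$, is a successor of $F_{j-1}$. Integrating the factors out from the last to the first, we see that the terms with given $F_0$ and $s$ have total integral at most $2^{-s-1}|F_0|$. So $\int_QZ\le\sum_F|F|$.

Let $W$ pass through the blocks of $F_0,\dots,F_s$, and let $x$ lie in its last interval. The steps inside the blocks contribute to $|T_W\theta(x)|$ at most
$$\sum_{j=0}^sY_{F_j}(x)\le c\e\big(\log(e+Z(x))+s+1\big).$$
The $s$ remaining steps contribute at most $s\e+V_\e(\theta;W)$. Finally, $F_1,\dots,F_s$ belong to $W$, and therefore $(s-1)\e\le V_\e(\theta;W)$.
\end{proof}

\section{An entropy decomposition}

For $\xi\in\R$ and $J\in\K$, let $\theta_\xi(J)=(ue_{-\xi})_J$. This is a martingale, and $|\theta_\xi(J)|\le u_J$. The essential feature of the next theorem is that the numbers $b_J$ do not depend on $\xi$.

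\begin{theorem}\label{decom}
Let $R\in\K$ and $1/d\le\e\le1$. There are numbers $b_J\ge0$, defined for $J\in\K$, $J\subset R$, such that
$$\sum_Jb_Ju(J)\le c\e^{-1}dL^2u(R),$$
and for every $\xi$, every chain $W$ of subintervals of $R$ and every $a\ge\max_{J\in W}u_J$,
$$V_{\e a}(\theta_\xi;W)\le cLa+\sum_{J\in W^\circ}b_Ju_J.$$
\end{theorem}

We deduce it from a statement about jumps of one fixed size. Below, $\tau_0\le1/2$ is a small absolute constant.

\begin{lemma}\label{key}
Let $R\in\K$ and $0<\tau\le\tau_0$. There is a family $\cB\subset\K$ of subintervals of $R$ such that
\begin{equation}\label{count}
\sum_{J\in\cB}u(J)\le c\tau^{-2}d\log(d/\tau)\,u(R),
\end{equation}
and every chain $W=(J_0,\dots,J_k)$ of subintervals of $R$ with $W^\circ\cap\cB=\emptyset$ has the following properties:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\frac12u_{J_0}\le u_J\le2u_{J_0}$ for $J\in W$;
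\item for each $\xi$ one can mark at most $c\log(1/\tau)$ steps of $W$ so that the oscillation of $\theta_\xi$ on any subchain without marked steps is at most $c\tau u_{J_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{decom}]
Let $j_0$ be the least integer with $2^{-j_0}\le\tau_0$, and let $m\ge j_0$ be an integer with $2^m\le cd$, to be fixed below. For $j_0\le j\le m$, let $\cB_j$ be the family from Lemma \ref{key} with $\tau=2^{-j}$.

Fix $W$ and $\xi$. Let ${\mathcal M}_j\subset W^\circ$ consist of the steps in $\cB_j$, together with the steps marked by (ii) in the maximal subchains having no step in $\cB_j$. Each such subchain starts at the top of $W$ or at a child of some $J\in\cB_j\cap W^\circ$, and the mean of $u$ over a child of $J$ is at most $2u_J$. Thus, by (i),
\begin{equation}\label{marks}
\sum_{J\in{\mathcal M}_j}u_J\le cL\Big(a+\sum_{J\in\cB_j\cap W^\circ}u_J\Big).
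\end{equation}

We claim that for a subchain $W'$ going from $I$ to $I'$,
\begin{equation}\label{claim}
|\theta_\xi(I)-\theta_\xi(I')|\le c2^{-m}a+c\sum_{j=j_0}^m2^{-j}\sum_{J\in{\mathcal M}_j\cap(W')^\circ}u_J.
\end{equation}
If $W'$ has no step in any ${\mathcal M}_j$, this follows from (ii) with $\tau=2^{-m}$. Otherwise, let $j$ be the least index for which $W'$ has a step $J\in{\mathcal M}_j$. If $j>j_0$, then (i) and (ii) with $\tau=2^{1-j}$ bound the left-hand side by $c2^{-j}u_J$. If $j=j_0$, let $J'$ and $J''$ be the first and the last steps of $W'$ in ${\mathcal M}_{j_0}$. By (i), $|\theta_\xi(I)|\le u_I\le cu_{J'}$ and $|\theta_\xi(I')|\le u_{I'}\le cu_{J''}$. This proves (\ref{claim}).

Take the least $m\ge j_0$ for which the first term on the right of (\ref{claim}) is at most $\e a$. Then $2^m\le c/\e\le cd$. Summing (\ref{claim}) over consecutive subchains and using (\ref{marks}), we get the required bound for $V_{\e a}$ with
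$$b_J=cL\sum_{j:\,J\in\cB_j}2^{-j}.$$
By (\ref{count}), $\sum_Jb_Ju(J)\le cdL^2\sum_{j\le m}2^ju(R)\le c\e^{-1}dL^2u(R)$.
\end{proof}

To prove Lemma \ref{key} we approximate $u$ by weights built from few frequencies. We first study such weights.

Let $n\ge1$, $0<\rho\le1/2$ and $N=\lceil16n^2\rho^{-4}\rceil$. For $\la\in\R^n$, consider the Bohr set
$$B=\{h\in\R:\operatorname{dist}(\la_ih,{\mathbb Z})\le\rho,\ i=1,\dots,n\}.$$
By a {\it scale} we mean the length of an interval of ${\mathscr D}$. A scale $\ell$ is {\it resonant} for $\la$ if there is $k\in{\mathbb Z}^n$ with
$$\max_i|k_i|\le N\quad\text{and}\quad\frac1{N\ell}\le|k\cdot\la|\le\frac N\ell.$$
Part (b) of the next lemma is a quantitative Kronecker theorem, and we prove it by the classical method of positive kernels.

\begin{lemma}\label{kron}
{\rm(a)} At most $cn\log N$ scales are resonant for $\la$.

{\rm(b)} Let $\ell_2\le\ell_1$ be scales, and assume that no scale in $[\ell_2,\ell_1]$ is resonant. Then every $y$ with $|y|\le2\ell_1$ lies within $\rho\ell_2$ of $B$.
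\end{lemma}

\begin{proof}
(a) Consider the nonzero numbers $|k\cdot\la|$ with $\max_i|k_i|\le N$. Let $a_1$ be the largest of them, and let $a_{j+1}$ be the largest one not exceeding $a_j/(2N)$. Write $a_j=k^j\cdot\la$. Suppose that this sequence has at least $s=6n$ terms. The sums $\sum_{j\le s}m_ja_j$ with integers $0\le m_j<N$ are distinct. Hence so are the integer vectors $\sum_{j\le s}m_jk^j$, and $N^{6n}\le(12nN^2+1)^n$. This is false, since $N\ge13n$. So there are fewer than $6n$ terms. Every resonant scale lies in one of the intervals $[1/(Na_j),2N^2/a_j]$, and each of them contains at most $c\log N$ scales.

(b) Write
$$F(h)=\prod_{i=1}^n\cos^{2N}(\pi\la_ih)=\sum_{\max|k_i|\le N}\gamma_ke^{2\pi i(k\cdot\la)h}.$$
Here $\gamma_k\ge0$, $\sum_k\gamma_k=1$ and $\gamma_0\ge(2N+1)^{-n}$. With $s=\ell_2/\sqrt N$,
$$\frac1s\int_{\R}F(h)e^{-\pi(h-y)^2/s^2}dh=\sum_k\gamma_ke^{-\pi s^2(k\cdot\la)^2}\cos\big(2\pi(k\cdot\la)y\big).$$
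For each $k$, either $|k\cdot\la|<1/(N\ell_1)$ or $|k\cdot\la|>N/\ell_2$. In the first case the cosine is nonnegative. So the right-hand side is at least $\gamma_0-e^{-\pi N}$. Outside $B$ we have $F\le e^{-\pi^2\rho^2N}$. Thus, if $B$ missed $[y-\rho\ell_2,y+\rho\ell_2]$, the left-hand side would be at most $2e^{-\pi\rho^2N}$. We would get $(2N+1)^{-n}\le3e^{-\pi\rho^2N}$, which is impossible since $\rho^2N\ge4n\sqrt N$.
\end{proof}

By a {\it Gibbs weight} with frequencies $\la\in\R^n$ we mean a function
$$P(y)=A\exp\Big(\sum_{i=1}^ns_i\cos2\pi(\la_iy+\phi_i)\Big),\qquad A>0,\quad 0\le s_i\le1.$$

\begin{lemma}\label{gibbs}
Let $0<\tau\le\tau_0$ and $\rho=\tau^2/(8n)$. Let $P$ be a Gibbs weight with frequencies $\la\in\R^n$, and let $W=(J_0,\dots,J_k)$ be a chain such that none of the scales $|J_i|$ is resonant for $\la$. Then $\frac9{10}\le P_J/P_{J_0}\le\frac{11}{10}$ for $J\in W$. Moreover, for each $\xi$ one can mark at most $c\log(1/\tau)$ steps of $W$ so that the oscillation of $J\mapsto(Pe_{-\xi})_J$ on any subchain without marked steps is at most $c\tau P_{J_0}$.
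\end{lemma}

\begin{proof}
Put $\d=\tau^2$ and $F=Pe_{-\xi}$. For $h\in B$, a shift by $h$ changes $\log P$ by at most $2\pi n\rho\le\d$. Hence
\begin{equation}\label{ap}
|P(y+h)-P(y)|\le2\d P(y)\qquad(y\in\R,\ h\in B).
\end{equation}

Let $J\in W$, and let $S\subset3J_0$ be an interval of length $\d|J|$. The interval $J$ contains at least $1/(6\d)$ disjoint intervals of length $3\d|J|$. By Lemma \ref{kron}(b), each of them contains a translate $S+h$ with $h\in B$. So (\ref{ap}) gives $\int_SP\le c\d\int_JP$.

Now suppose that $J+y\subset J_0$, $h\in B$ and $|h-y|\le\d|J|$. The symmetric difference of $J+y$ and $J+h$ is covered by two intervals $S$ as above. Together with (\ref{ap}) this shows that
\begin{equation}\label{shift}
|F_{J+y}-e_{-\xi}(h)F_J|\le c\d P_J.
\end{equation}
Set
$$\ell=\min\{|h|:h\in B,\ |e_\xi(h)-1|\ge\tau\},$$
with $\ell=\infty$ if there is no such $h$.

Let $J\subset I$ be intervals of $W$ with $|I|\le\ell$. Then $I$ is tiled by translates $J+y$ with $|y|\le|I|-|J|$. For each such $y$, Lemma \ref{kron}(b) provides $h\in B$ with $|h-y|\le\d|J|$. Then $|h|<\ell$, and so $|e_\xi(h)-1|<\tau$. Averaging (\ref{shift}) over these $y$, we obtain
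\begin{equation}\label{small}
|F_I-F_J|\le c\tau P_J.
\end{equation}
For $\xi=0$ we have $\ell=\infty$, and (\ref{small}) proves the first assertion, provided $\tau_0$ is small.

Next, let $J\in W$ and $|J|\ge\ell/\d$. Apply (\ref{shift}) with $y=0$ and with the point $h$ at which the minimum $\ell$ is attained. This gives $\tau|F_J|\le c\d P_J$, that is,
\begin{equation}\label{large}
|F_J|\le c\tau P_J.
\end{equation}

Mark the steps $(J_{i-1},J_i)$ with $|J_{i-1}|>\ell$ and $|J_i|<\ell/\d$. There are at most $c\log(1/\tau)$ of them. On a subchain with at least one step and no marked steps, either all lengths are at most $\ell$ or all are at least $\ell/\d$. So either (\ref{small}) or (\ref{large}) applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
For a positive function $P$ set
$${\mathcal E}_J(P)=\int_J\Big(u\log\frac uP-u+P\Big)dx.$$
The integrand is nonnegative. By Jensen's inequality and (\ref{rh}), the constant $P=u_R$ satisfies
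$${\mathcal E}_R(u_R)=d\int_Ru\log(u/u_R)^{1/d}dx\le d\,u(R)\log C_0.$$

We say that $P$ {\it fits} $J$ if
\begin{equation}\label{fit}
\Big|\int_J(u-P)e_{-\xi}\,dx\Big|\le\tau\int_J(u+P)\,dx\qquad\text{for all }\xi\in\R.
\end{equation}
If $P$ does not fit $J$, then $\int_J(u-P)\varphi>\tau\int_J(u+P)$ for some function $\varphi(y)=\cos2\pi(\la y+\phi)$. We call the replacement of $P$ by $Pe^{\tau\varphi/2}$ a {\it correction} at $J$. Since $e^x\le1+x+x^2$ for $|x|\le1$,
\begin{equation}\label{gain}
\begin{split}
{\mathcal E}_J(P)-{\mathcal E}_J(Pe^{\tau\varphi/2})&\ge\frac\tau2\int_J(u-P)\varphi-\frac{\tau^2}4\int_JP\\
&\ge\frac{\tau^2}4\int_J(u+P).
\end{split}
\end{equation}
Hence, after finitely many corrections we reach a function which fits $J$.

Start with $P=u_R$ at $R$ and move down the tree. At each $J$, take the function obtained at the parent and correct it until it fits $J$. Call the result $P^J$, and let $\nu_J$ be the number of corrections made at $J$. As ${\mathcal E}_J$ is additive over the children of $J$, the gains (\ref{gain}) of all corrections add up to at most ${\mathcal E}_R(u_R)$. In particular, there is a positive integer $n\le cd\tau^{-2}$ such that
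$$\sum_J\nu_Ju(J)\le\frac n2u(R).$$
Call $J$ {\it regular} if $\sum_{J\subset I\subset R}\nu_I\le n$, and call the maximal non-regular intervals {\it terminal}. By Chebyshev's inequality, the terminal intervals have total $u$-measure at most $u(R)/2$. In particular, $R$ is regular.

For regular $J$, the function $P^J$ is a Gibbs weight whose frequency vector, padded with zeros, lies in $\R^n$. Define resonance with this $n$ and with $\rho=\tau^2/(8n)$, so that $\log N\le c\log(d/\tau)$. Put a regular interval $J$ which is not a leaf
\begin{list}{\labelitemi}{\leftmargin=1em}
\item in $\cB'$, if $|J|$ or $|J|/2$ is resonant for the frequencies of $P^J$;
\item in $\cB''$, if $J\notin\cB'$ and a correction is made at a child of $J$.
\end{list}

Going down the tree only adds frequencies, and this can only enlarge the set of resonant scales. So Lemma \ref{kron}(a), applied at the smallest regular interval containing a given point, shows that $\sum_{J\in\cB'}\chi_J\le cn\log N$. Therefore,
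$$\sum_{J\in\cB'}u(J)\le c\tau^{-2}d\log(d/\tau)\,u(R).$$
Let $J\in\cB''$, and let a correction be made at its child $J'$. By Lemma~\ref{gibbs} and by (\ref{fit}) with $\xi=0$, we have $\int_{J'}P^J\ge u(J)/10$. So the first correction at $J'$ gains at least $\tau^2u(J)/40$, and hence
$$\sum_{J\in\cB''}u(J)\le c\tau^{-2}d\,u(R).$$

Now discard everything built on the terminal intervals and below them, and repeat the construction with each terminal interval in the role of $R$. Continue until the tree is exhausted, and let $\cB$ be the union of all the families $\cB'$ and $\cB''$. The starting intervals have total $u$-measure at most $2u(R)$, so (\ref{count}) holds.

Finally, let $W^\circ\cap\cB=\emptyset$ and $k\ge1$. The parent of a terminal interval belongs to $\cB$. Hence a single Gibbs weight $P$ fits every interval of $W$, and none of the scales $|J_i|$ is resonant for its frequencies. By (\ref{fit}),
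$$|\theta_\xi(J)-(Pe_{-\xi})_J|\le\tau(u_J+P_J)\qquad(J\in W,\ \xi\in\R).$$
For $\xi=0$ this reads $|u_J-P_J|\le\tau(u_J+P_J)$. Thus (i) and (ii) follow from Lemma \ref{gibbs}, if $\tau_0$ is small.
\end{proof}

\section{Proof of Theorem \ref{dom}}

\subsection{The sparse family}
Put $Q_0$ in $\cS$. If $Q\in\cS$, add to $\cS$ its successors, that is, the maximal $J\in\K$, $J\subset Q$, with $u_J>4u_Q$ or $v_J>4v_Q$. They cover at most half of $Q$, so $\cS$ is sparse. By (\ref{rh}) and Doob's inequality in $L^{1+1/d}$,
\begin{equation}\label{triv}
\Lambda(\cS,u)\le cd.
\end{equation}

Let $\K_Q$ be the tree of all $J\in\K$, $J\subset Q$, which are not strictly contained in a successor of $Q$. Every step in $\K$ belongs to exactly one of these trees. For $J\in\K_Q$ we have $u_J\le8u_Q$ and $v_J\le8v_Q$. Hence, if $G\ge0$ is constant on the children of the leaves of $\K_Q$, then
\begin{equation}\label{unw}
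\int_QGv\,dx\le16v_Q\int_QG\,dx.
\end{equation}

Consider the martingales $\theta^Q_\xi=\theta_\xi/(8u_Q)$ on $\K_Q$. They are bounded by $1$, and for $x\in J\in\K_Q$,
\begin{equation}\label{change}
|e_\xi(x)\theta^Q_\xi(J)-e_\la(x)\theta^Q_\la(J)|\le2\pi|\xi-\la||J|.
\end{equation}

Choose a step function $\xi(x)$ at which the expression defining $\C_{\K}u(x)$ is at least half of its supremum. For $x\in Q$, let $W_Q(x)$ be the chain of all intervals of $\K_Q$ containing $x$. Set
$$g_Q(x)=\big|T_{W_Q(x)}\theta^Q_{\xi(x)}(x)\big|,\qquad\b_Q=\frac1{v(Q)}\int_Qg_Qv\,dx,$$
with $g_Q=0$ outside $Q$. Then $\C_{\K}u\le16\sum_Qu_Qg_Q$, and (\ref{form}) follows.

\subsection{Selection of frequencies}
The construction in the next lemma is essentially that of Carleson \cite{C}.

\begin{lemma}\label{select}
Let $Q\in\cS$ and $n\ge1$. There are a union $E$ of leaves of $\K_Q$ and a finite list $\cT$ of pairs $(I,\la)\in\K_Q\times\R$ such that
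$$|E|\le c2^{-n}|Q|,\qquad\sum_{(I,\la)\in\cT}|I|\le2^{cdn}|Q|,$$
and the following holds. If $J\in\K_Q$, $J\not\subset E$ and $|\theta^Q_\xi(J)|>2^{-n}$, then there is $(I,\la)\in\cT$ with $J\subset I$ and $|\xi-\la||J|\le2^{cdn}$.
\end{lemma}

\begin{proof}
Let $\eta=2^{-n-2}$ and $A=2^{2dn}$. Write $u/(8u_Q)=u'+u''$, where $u'$ is the part of this function on the set where it does not exceed $A$. Then $\int_Q(u')^2\le A|Q|$, and by (\ref{rh}), $\int_Qu''\le C_04^{-n}|Q|$. So the union $E'$ of all $J\in\K_Q$ with $(u'')_J>\eta$ has measure at most $c2^{-n}|Q|$.

We move down $\K_Q$ with a trigonometric polynomial $q$, starting from $q=0$. At $J$ we take the polynomial obtained at the parent. As long as there is $\la$ for which $z=((u'-q)e_{-\la})_J$ satisfies $|z|>\eta$, we add $\eta\frac z{|z|}e_\la$ to $q$ and append $(J,\la)$ to $\cT$. Each such operation decreases $\int_J|u'-q|^2$ by $(2\eta|z|-\eta^2)|J|\ge\eta^2|J|$. Hence $\sum_{\cT}|I|\le A\eta^{-2}|Q|$.

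Let $\nu=2^nA\eta^{-2}\le2^{cdn}$, and let $E=E'\cup\{\sum_{\cT}\chi_I>\nu\}$. Then $|E|\le c2^{-n}|Q|$. Suppose that $J\not\subset E$ and $|\theta^Q_\xi(J)|>4\eta$. The final polynomial $q$ at $J$ satisfies $|(qe_{-\xi})_J|>2\eta$, and it has at most $\nu$ terms, each of modulus $\eta$. Therefore one of its frequencies $\la$ satisfies $|(e_{\la-\xi})_J|>2/\nu$, and so $|\xi-\la||J|\le\nu$.
\end{proof}

\subsection{Estimates on one tree}
For $m\ge0$, let $G_{Q,m}(x)$ be the supremum of $|T_W\theta^Q_\xi(x)|$ over all $\xi$ and all chains $W$ in $\K_Q$ on which $|\theta^Q_\xi|\le2^{-m}$. Denote by $\|\cdot\|_{2,Q}$ the norm in $L^2(Q,dx/|Q|)$.

\begin{lemma}\label{onetree}
For $m\ge0$,
\begin{equation}\label{gm}
\|G_{Q,m}\|_{2,Q}\le cd(m+1)2^{-m},
\end{equation}
and for $1/d\le\e\le1$,
\begin{equation}\label{beta}
\b_Q\le c\e dL+\frac c{|Q|}\int_Q\sup_\xi V_\e\big(\theta^Q_\xi;W_Q(x)\big)dx.
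\end{equation}
\end{lemma}

Since $g_Q\le G_{Q,0}$, estimates (\ref{unw}) and (\ref{gm}) give $\b_Q\le cd$.

\begin{proof}
For $m\ge1$ and $\eta=2^{-m}$, set
$$\Gamma_m(x)=\sup\big(|T_W\theta^Q_\xi(x)|-(c_1+1)V_{4\eta}(\theta^Q_\xi;W)\big)_+,$$
where the supremum is over all $\xi$ and all chains $W=(J_0,\dots,J_k)$ in $\K_Q$ with $|\theta^Q_\xi(J_0)|>\eta$. We first show that
\begin{equation}\label{gam}
\|\Gamma_m\|_{2,Q}\le cdm2^{-m}.
\end{equation}

Let $n\ge m$, and take $E$ and $\cT$ from Lemma \ref{select}. For each $(I,\la)\in\cT$, apply Lemma \ref{expl} with parameter $6\eta$ to $\theta^Q_\la$ on the subtree of $\K_Q$ with top~$I$. The sum $Z$ of the resulting functions satisfies $\int_QZ\le2^{cdn}|Q|$. So, outside a set of measure $c2^{-n}|Q|$, we have $x\notin E$ and $\log(e+Z(x))\le cdn$.

Take such a point $x$, and take $\xi$ and $W$ as above with $x\in J_k$. Let $(I,\la)$ be the pair provided by Lemma \ref{select} for $J_0$. By (\ref{change}), there is $i_0\le cdn$ such that
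$$|e_\xi(x)\theta^Q_\xi(J_i)-e_\la(x)\theta^Q_\la(J_i)|\le2^{i_0-i}\eta\qquad(i\ge i_0).$$
The first $i_0$ steps of $W$ contribute at most $4\eta i_0+V_{4\eta}(\theta^Q_\xi;W)$. If $k>i_0$, then $W'=(J_{i_0},\dots,J_k)$ satisfies $V_{6\eta}(\theta^Q_\la;W')\le V_{4\eta}(\theta^Q_\xi;W)$, and so
$$|T_{W'}\theta^Q_\xi(x)|\le|T_{W'}\theta^Q_\la(x)|+4\eta\le c\eta dn+c_1V_{4\eta}(\theta^Q_\xi;W).$$
Thus $|\{\Gamma_m>c\eta dn\}|\le c2^{-n}|Q|$ for every $n\ge m$, and (\ref{gam}) follows.

Now let $|\theta^Q_\xi|\le2^{-m}$ on $W$. For $j\ge m$, let $W_j$ be the subchain on which the running maximum of $|\theta^Q_\xi|$ along $W$ lies in $(2^{-j-1},2^{-j}]$. If $W_j$ is nonempty, then $|\theta^Q_\xi|>2^{-j-1}$ at its first interval, and the oscillation of $\theta^Q_\xi$ on $W_j$ is at most $4\cdot2^{-j-1}$. Hence $|T_{W_j}\theta^Q_\xi|\le\Gamma_{j+1}$. The step entering $W_j$ contributes at most $2^{1-j}$. Therefore,
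$$G_{Q,m}\le\sum_{j\ge m}(\Gamma_{j+1}+2^{1-j}),$$
and (\ref{gm}) follows from (\ref{gam}).

To prove (\ref{beta}), choose $m\ge1$ with $2^{-m}\le\e\le4\cdot2^{-m}$. Then $m\le cL$. Cut $W_Q(x)$ at the first interval where $|\theta^Q_{\xi(x)}|>2^{-m}$, if there is one. Estimating separately the part before this interval, the step entering it, and the rest, we get
$$g_Q(x)\le G_{Q,m}(x)+\e+\Gamma_m(x)+(c_1+2)\sup_\xi V_\e\big(\theta^Q_\xi;W_Q(x)\big).$$
The right-hand side is constant on the children of the leaves of $\K_Q$. It remains to use (\ref{unw}), (\ref{gm}) and (\ref{gam}).
\end{proof}

\subsection{Proof of (\ref{packu})}
Fix $R\in\cS$ and $1/d\le\e\le1$, and take the numbers $b_J$ from Theorem \ref{decom}. For $Q\in\cS$, $Q\subset R$, we apply that theorem with $a=8u_Q$ and insert the result in (\ref{beta}). Since $L\le\e dL$, we obtain
\begin{equation}\label{bq}
\b_Q\le c_2\e dL+\frac c{u(Q)}\sum_Jb_Ju(J),
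\end{equation}
where the sum is over the intervals of $\K_Q$ other than leaves. These families of intervals are disjoint for different $Q$. Increasing $c_2$, we may assume that $\b_Q\le c_2d$ for all $Q$.

If $t<2c_2L$, then (\ref{packu}) follows from (\ref{triv}). If $t>c_2d$, then $\cS_t$ is empty. In the remaining case take $\e=t/(2c_2dL)\in[1/d,1]$. By (\ref{bq}),
$$\frac t2\sum_{Q\in\cS_t,\,Q\subset R}u(Q)\le c\sum_Jb_Ju(J)\le c\,\frac{d^2L^3}t\,u(R),$$
which is (\ref{packu}).

\subsection{Proof of (\ref{packv})}
Fix $R\in\cS$, and put
$$\cS'=\{Q\in\cS_t:Q\subset R\},\qquad\Sigma=\sum_{Q\in\cS'}v(Q).$$
Choose $n$ with $2d^2\le2^n<4d^2$, so that $n\le cL$. Let $E_Q$ and $\cT_Q$ be given by Lemma \ref{select} with this $n$, and set $h_Q=G_{Q,n}+G_{Q,0}\chi_{E_Q}$. By (\ref{unw}), (\ref{gm}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{hq}
\int_Qh_Qv\,dx\le c\big(dn2^{-n}+d2^{-n/2}\big)v(Q)\le cv(Q).
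\end{equation}

For $I\in\K_Q$ and $\la\in\R$, consider $T^*\theta^Q_\la$ computed on the subtree of $\K_Q$ with top $I$. On each leaf, replace this function by its maximum over the leaf, and call the result $Y^Q_{I,\la}$. This increases the function by at most~$4$. So, by (\ref{jn}), there is an absolute constant $C_2\ge1$ such that
\begin{equation}\label{ey}
\int_I\exp(c_0Y^Q_{I,\la})\,v\,dx\le C_2v_Q|I|.
\end{equation}
Define
$$Z(x)=\sum_{Q\in\cS'}\sum_{(I,\la)\in\cT_Q}\chi_I(x)\,e^{c_0Y^Q_{I,\la}(x)}\prod_{\substack{Q'\in\cS'\\ x\in Q'\subsetneq Q}}C_2^{-1}e^{c_0Y^{Q'}_{Q',\la}(x)}.$$
In each term, the factors associated with intervals strictly containing $Q'$ are constant on $Q'$. Hence, by (\ref{ey}), we may remove the factors of the product one by one, starting from the smallest intervals $Q'$, without decreasing the integral against $v$. This gives
\begin{equation}\label{iz}
\int_RZv\,dx\le C_2\sum_{Q\in\cS'}v_Q\sum_{(I,\la)\in\cT_Q}|I|\le2^{cdn}\Sigma.
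\end{equation}

We claim that for $x\in R$,
\begin{equation}\label{point}
\sum_{Q\in\cS'}g_Q(x)\le\sum_{Q\in\cS'}(h_Q(x)+c)\chi_Q(x)+cdn+c\log(e+Z(x)).
\end{equation}
Let $\xi=\xi(x)$. Call $Q\in\cS'$ {\it active} if $x\in Q\setminus E_Q$ and $|\theta^Q_\xi(J)|>2^{-n}$ for some $J\in W_Q(x)$. If $Q$ is not active, then $g_Q(x)\le h_Q(x)$. So we may assume that there is an active interval. Let $Q_1$ be the largest one, and let $Q_2\supset\dots\supset Q_s$ be all the smaller intervals of $\cS'$ containing $x$. Let $J$ be the first interval of $W_{Q_1}(x)$ with $|\theta^{Q_1}_\xi(J)|>2^{-n}$, and let $(I,\la)\in\cT_{Q_1}$ be the pair provided for it by Lemma \ref{select}.

The steps of $W_{Q_1}(x)$ down to $J$ contribute at most $h_{Q_1}(x)+2$. Below $J$, there are altogether at most $cdn$ steps $J'\ni x$ with $|\xi-\la||J'|>1$, and each contributes at most $2$. In the other steps we replace $\xi$ by $\la$. By (\ref{change}), the resulting error is at most $c$ for each $Q_j$. Thus,
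$$\sum_{j=1}^sg_{Q_j}(x)\le h_{Q_1}(x)+cdn+cs+Y^{Q_1}_{I,\la}(x)+\sum_{j=2}^sY^{Q_j}_{Q_j,\la}(x).$$
By the definition of $Z$, the last two terms add up to at most $c\log(e+Z(x))+cs$. This proves (\ref{point}).

Integrate (\ref{point}) against $v$. By (\ref{hq}), (\ref{iz}) and Jensen's inequality,
$$t\Sigma\le c\Sigma+cdn\,v(R)+cv(R)\log\Big(e+2^{cdn}\frac{\Sigma}{v(R)}\Big)\le c_3\Sigma+cdL\,v(R).$$
Here we used that $\log(e+ab)\le\log(e+a)+b$ for $a,b\ge0$. For $t\ge2c_3$ this gives (\ref{packv}). Theorem \ref{dom} is proved.

\section{Proof of Theorem \ref{main}}

In this section the constants depend only on $p$. We need the mixed $A_p$-$A_\infty$ estimate for $\cA_{\cS}$ with packing constants in place of the $A_\infty$ characteristics. This form is implicit in \cite{HL,HLi}, and we recall the proof; see \cite{GL} for recent estimates of this type on filtered spaces.

\begin{lemma}\label{mixed}
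For a finite sparse family $\cS$ and $w\in A_p$,
$$\|\cA_{\cS}\|_{L^p(w)}\le c\|w\|_{A_p}^{1/p}\big(\Lambda(\cS,\si)^{1/p}+\Lambda(\cS,w)^{1/p'}\big).$$
\end{lemma}

\begin{proof}
By the testing theorem of \cite{LSU}, $\|\cA_{\cS}\|_{L^p(w)}$ is at most a constant multiple of
$$\sup_{R}\frac{\big\|\sum_{Q\subset R}\si_Q\chi_Q\big\|_{L^p(w)}}{\si(R)^{1/p}}+\sup_{R}\frac{\big\|\sum_{Q\subset R}w_Q\chi_Q\big\|_{L^{p'}(\si)}}{w(R)^{1/p'}},$$
where $R\in{\mathscr D}$ and all sums are over $\cS$. Since $\|\si\|_{A_{p'}}^{1/p'}=\|w\|_{A_p}^{1/p}$, it suffices by symmetry to estimate the first term. By \cite{COV},
$$\Big\|\sum_{Q\subset R}\si_Q\chi_Q\Big\|_{L^p(w)}^p\le c\sum_{Q\subset R}\si_Qw(Q)\Big(\frac1{w(Q)}\sum_{Q'\subset Q}\si_{Q'}w(Q')\Big)^{p-1}.$$
Let $\a=\min(1,\frac1{p-1})$, $a=1-\a(p-1)$ and $b=1-\a$. Then $a,b\ge0$, $a+b<1$, and $\si_{Q'}w_{Q'}\le\|w\|_{A_p}^\a\si_{Q'}^aw_{Q'}^b$. By sparseness and the inequalities of H\"older and Kolmogorov,
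$$\sum_{Q'\subset Q}\si_{Q'}^aw_{Q'}^b|Q'|\le2\int_QM(\si\chi_Q)^aM(w\chi_Q)^bdx\le c\si_Q^aw_Q^b|Q|.$$
Therefore,
$$\Big\|\sum_{Q\subset R}\si_Q\chi_Q\Big\|_{L^p(w)}^p\le c\|w\|_{A_p}^{1-a}\sum_{Q\subset R}\si(Q)(w_Q\si_Q^{p-1})^a\le c\|w\|_{A_p}\Lambda(\cS,\si)\si(R),$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{red}) and duality, it suffices to estimate $\int(\C_{\K}f)g$. Here $\K$ is a tree with top $Q_0$, the functions $f$ and $g\ge0$ are supported in $Q_0$, and $\|f\|_{L^p(w)}=\|g\|_{L^{p'}(\si)}=1$.

Fix $1<q<s<\min(p,p')$. Let $M_\si$ be the maximal operator with respect to $\si\,dx$ over the dyadic subintervals of $Q_0$, and define $M_w$ likewise. On $Q_0$ set
$$U=M_\si(|f/\si|^s)^{1/s},\qquad u=U\si,\qquad v=M_w((g/w)^s)^{1/s}\,w.$$
Then $|f|\le u$ and $g\le v$ almost everywhere, and $\|u\|_{L^p(w)}+\|v\|_{L^{p'}(\si)}\le c$.

Let $J\subset Q_0$ be dyadic. The intervals containing $J$ contribute to $U$ a constant on $J$. Applying Kolmogorov's inequality to the contribution of the other intervals, as in \cite{CR}, we get
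\begin{equation}\label{cr}
\Big(\frac1{\si(J)}\int_JU^q\si\,dx\Big)^{1/q}\le c\inf_JU.
\end{equation}
In particular, $u(R)/\si(R)\le c\,u(Q)/\si(Q)$ for dyadic $Q\subset R\subset Q_0$. The same argument applies to $v$ and $w$. So for every family $\cS\subset\K$,
\begin{equation}\label{trans}
\Lambda(\cS,\si)\le c\Lambda(\cS,u),\qquad\Lambda(\cS,w)\le c\Lambda(\cS,v).
\end{equation}

Next we verify (\ref{rh}). By the sharp reverse H\"older inequality \cite{HPR}, $(\si^\kappa)_J\le2(\si_J)^\kappa$ for $1\le\kappa\le1+1/(4\|\si\|_{A_\infty})$. Take $d=c\|\si\|_{A_\infty}$ with $c$ so large that $r=1+1/d$ is less than $q$ and $\kappa=1+\frac{q(r-1)}{q-r}$ lies in this range. By H\"older's inequality and (\ref{cr}),
$$(u^r)_J\le\big((U^q\si)_J\big)^{r/q}\big((\si^\kappa)_J\big)^{1-r/q}\le c\big(\si_J\inf_JU\big)^r\le c(u_J)^r.$$

Put $u_1=(\operatorname{Re}f+3u)/4$ and $u_2=(\operatorname{Im}f+3u)/4$. Both functions lie between $u/2$ and $u$, so they also satisfy (\ref{rh}) and (\ref{trans}). Moreover,
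$$\C_{\K}f\le4\C_{\K}u_1+4\C_{\K}u_2+6\C_{\K}u.$$
The three terms are treated in the same way, and we consider the last one. Apply Theorem \ref{dom}, and split the coefficients $\b_Q$ according to their size. We get
$$\int(\C_{\K}u)v\,dx\le c\|\cA_{\cS}\|_{L^p(w)}+c\sum_tt\|\cA_{\cS_t}\|_{L^p(w)},$$
where $t$ runs over the powers of $2$ for which (\ref{packu}) and (\ref{packv}) hold and $\cS_t\ne\emptyset$. There are at most $cL$ of them, and they do not exceed $cd$.

By sparseness, $\Lambda(\cS,\si)\le2\|\si\|_{A_\infty}$ and $\Lambda(\cS,w)\le2\|w\|_{A_\infty}$. Hence, by Lemma \ref{mixed},
$$\|\cA_{\cS}\|_{L^p(w)}\le c\|w\|_{A_p}^{1/p}\big(d^{1/p}+\|w\|_{A_\infty}^{1/p'}\big).$$
Using also (\ref{packu}), (\ref{packv}) and (\ref{trans}), we obtain
$$t\|\cA_{\cS_t}\|_{L^p(w)}\le c\|w\|_{A_p}^{1/p}\Big(t\min\Big(d,\frac{d^2L^3}{t^2}\Big)^{1/p}+t\Big(\frac{dL}t\Big)^{1/p'}\Big).$$
Since $t\le cd$, the second term in the brackets is at most $cdL$. If $p\ge2$, the first term is at most $t^{1-2/p}d^{2/p}L^{3/p}\le cdL^{3/2}$. If $p<2$, it is at most
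$$t\,d^{\frac1p-\frac12}\Big(\frac{d^2L^3}{t^2}\Big)^{1/2}=d^{\frac12+\frac1p}L^{3/2}.$$
Summing over $t$ and recalling that $d=c\|\si\|_{A_\infty}$, we arrive at the estimate of Theorem \ref{main}.
\end{proof}

\end{document}
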